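\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ie}{\mathcal I_e}
\newcommand{\one}{\mathbf 1}
\newcommand{\NL}{N^{\mathrm L}}
\newcommand{\NR}{N^{\mathrm R}}
\newcommand{\emp}{h^{\mathrm{emp}}}
\newcommand{\ful}{h^{\mathrm{ful}}}

\begin{document}

\title[Invariant measures of inhomogeneous exclusion]{Invariant measures and synchronization of the exclusion process with a slow bond or arbitrary biased rates}
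\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Busemann process, disorder, exclusion process, invariant measure, one force--one solution, shock, slow bond, synchronization}
\subjclass[2020]{60K35, 60K37, 82C22, 37H15}

\begin{abstract}
We determine all invariant measures of the totally asymmetric simple exclusion process with a slow bond. The extremal ones are the frozen step configurations and one continuous increasing family that runs from the empty state to the full state. This rests on a structure theorem for nearest-neighbor exclusion on $\Z$ with arbitrary bond-dependent rates that are uniformly biased to the right. Apart from blocking measures, the extremal invariant measures are totally ordered and the current is unimodal along this order. Hence no stationary shock carries a current, and at most two extremal measures carry any given positive current below the maximum. Each extremal measure obeys a one force--one solution principle. When the rates are constant outside a finite set, every positive current below the maximum occurs exactly twice. If the defect also lowers the maximal current, that current occurs once, and we find the pullback limit of every initial condition with asymptotic densities off the shock line.
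\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The exclusion process on $X=\{0,1\}^\Z$ with bond-dependent rates has generator
\begin{equation}\label{gen}
LF(\eta)=\sum_{x\in\Z}\bigl[p_x\eta(x)(1-\eta(x+1))+q_x\eta(x+1)(1-\eta(x))\bigr]\bigl[F(\eta^{x,x+1})-F(\eta)\bigr],
\end{equation}
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. For constant rates $p>q$, Liggett \cite{Lig76} proved in 1976 that the extremal invariant measures are the Bernoulli measures $\nu_\rho$ and a countable family of blocking measures. Bramson, Liggett and Mountford \cite{BLM} extended the classification to translation invariant kernels of finite range. Both works compare an unknown invariant measure with explicit ones and with its own translates.

Changing a single rate removes both tools. The best known example is the \emph{slow bond} model of Janowsky and Lebowitz \cite{JL92,JL94}, the totally asymmetric process (TASEP) with
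\begin{equation}\label{slow}
q_x\equiv0,\qquad p_x=1\ \text{ for }x\ne0,\qquad p_0=r\in(0,1).
\end{equation}
Another is the process with random rates \cite{TB,CL}. In neither case is there a formula for the invariant measures that carry a current. This paper addresses the problem of classifying them.

\subsection{Main contributions}
We assume throughout that the rates are bounded and uniformly biased to the right, as in \eqref{rates}.
\begin{enumerate}[label={\rm(\roman*)}]
\item We list all extremal invariant measures of the slow bond model, for every $r\in(0,1)$ (Corollary \ref{cor:slow}).
\item For arbitrary rates, the extremal invariant measures that are not blocking measures form a chain. Along it the current increases strictly, stays at its maximum, and then decreases strictly (Theorem \ref{thm:chain}). No stationarity or regularity of the rates is assumed, so this applies to every realization of a random environment.
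\item For rates that are constant outside a finite set, we construct all extremal measures of nonmaximal current. We prove uniqueness at the maximal current whenever the defect lowers it (Theorem \ref{thm:local}).
\item Every extremal measure is the law of a unique stationary solution driven by the noise (Theorem \ref{thm:1f1s}). For local defects these solutions attract deterministic initial conditions according to their asymptotic densities (Theorem \ref{thm:sync}).
\end{enumerate}
Two things are not proved. For general rates we do not determine which currents occur. Also, outside the case covered by (iii), we do not count the extremal measures of maximal current. See Section \ref{sec:OP}.

\subsection{Slow bonds, disorder, and invariant measures}
Sepp\"al\"ainen \cite{Sep} obtained the hydrodynamic limit of \eqref{slow}. Basu, Sidoravicius and Sly \cite{BSiS} proved that every $r<1$ lowers the maximal current. Liggett's book \cite{Lig99} gives a conjectural description of the invariant measures, building on \cite{JL92,JL94} and unpublished work of Bramson. The closest earlier work is that of Basu, Sarkar and Sly \cite{BSaS}. They used last-passage geometry to construct invariant measures with the predicted behavior at $\pm\infty$ and to prove convergence from the step initial condition. To our knowledge it has remained open whether other invariant measures exist.

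For general rates, Chayes and Liggett \cite{CL} gave conditions for the existence and for the nonexistence of nonreversible invariant measures. Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} studied invariant measures in ergodic random environments that are covariant under translations of the environment. Theorem \ref{thm:chain} concerns all invariant measures of one fixed environment.

\subsection{Busemann process and superposition}
Our strategy comes from the work of Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} on the KPZ equation. They realize all stationary solutions in one noise, as the \emph{Busemann process}, and trap any other solution between two members of this ordered family. The trap closes because solutions of different slopes depend on different parts of the distant past, and linearity of the stochastic heat equation allows the irrelevant parts to be discarded. The recent paper \cite{DSY} classifies the invariant measures of half-space last-passage percolation through a one force--one solution principle.

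The process \eqref{gen} is not linear. In place of linearity we use Lemma \ref{lm:super}: the minimum of two height functions evolves as a solution, up to an error whose tail is geometric uniformly in time. Its proof dominates a process of labels by a blocking measure, a device of Bal\'azs and Sepp\"al\"ainen \cite{BS}. Approximate variational formulas of this kind for constant rates appear in \cite{ACH}. We need a version for general rates and with a boundary. Lemma \ref{lm:word} adapts Liggett's count of sign changes \cite{Lig76}.

The main obstacle is the possibility of a stationary shock. For the KPZ equation the corresponding case was left open in \cite{JRS}, and Dunlap and Sorensen \cite{DS} excluded it by showing that the shock position is not tight. No stationary measure is explicit here, so we argue differently. The flux through a stationary shock is determined, up to a tight error, by the noise on its left, and also by the noise on its right. Independence forces the flux to have bounded fluctuations. Since the flux is an integer, this produces a periodic factor of the Poisson noise, which is impossible. This last step is the time analogue of an argument of Aizenman, Goldstein and Lebowitz \cite{AGL}.

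\subsection{Notation and conventions}
\emph{Bond} $x$ joins sites $x$ and $x+1$. Configurations are ordered coordinatewise and carry the product topology. The point masses at the empty and full configurations are $\delta_{\mathbf0}$ and $\delta_{\mathbf1}$. The \emph{left} and \emph{right densities} of $\eta$ are the limits of $n^{-1}\sum_{x=1}^n\eta(-x)$ and $n^{-1}\sum_{x=1}^n\eta(x)$, when they exist. The set of extremal invariant measures of \eqref{gen} is $\Ie$. Every invariant measure is a mixture of these. We write $o(t)$ for a term that tends to zero in probability after division by $t$.

\section{Solutions of the exclusion process}\label{sec:setting}

\subsection{Probability space}
The standing assumption is that, for constants $\underline p,\overline p$ and $\kappa\in(0,1)$,
\begin{equation}\label{rates}
0<\underline p\le p_x\le\overline p<\infty\qquad\text{and}\qquad 0\le q_x\le\kappa p_x\qquad\text{for all }x\in\Z.
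\end{equation}
On $(\Omega,\cF,\P)$, each bond $x$ carries independent Poisson processes on $\R$ of \emph{right arrows} at rate $p_x$ and \emph{left arrows} at rate $q_x$. A right arrow sorts $(\eta(x),\eta(x+1))$ into increasing order. Call this map $\mathsf r_x$. A left arrow sorts the pair into decreasing order.

In any bounded time interval, the bonds without arrows cut $\Z$ into finite pieces. So the arrows define continuous maps $S_{s,t}:X\to X$, which run the process from all initial conditions at once. The arrows up to time $t$ generate $\cF_t$. The time shifts $\Theta_t$ are mixing and $\bigcap_t\cF_t$ is trivial.

The \emph{reflection} $\eta(x)\mapsto1-\eta(1-x)$ turns the process into one with rates $(p_{-x},q_{-x})$. It preserves \eqref{rates} and particle fluxes, and it reverses the order of configurations.

\subsection{Height functions and comparison}
A \emph{height function} of $\eta$ is an integer-valued function on bonds with $h(x-1)-h(x)=\eta(x)$. We let $h_t(x)-h_s(x)$ be the net flux of particles to the right through bond $x$. A right or left arrow on $x$ then replaces $h(x)$ by
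\begin{equation}\label{update}
\min\{h(x-1),h(x+1)+1\}\qquad\text{or}\qquad\max\{h(x-1)-1,h(x+1)\},
\end{equation}
respectively. An evolving height function \emph{follows the arrows at $x$} if its value at $x$ changes only at arrows on $x$, and then by \eqref{update}.

The dynamics with a \emph{sink at $b$} keeps the sites $x>b$ empty. A right arrow on $b$ removes the particle at $b$, if there is one, so it replaces $h(b)$ by $h(b-1)$. Left arrows on $b$ have no effect. The following facts hold arrow by arrow, and we use them freely.
\begin{itemize}
\item Both dynamics preserve the order of configurations and the order of height functions.
\item From the same initial data, the sink dynamics gives a smaller configuration than \eqref{gen} and a larger height function on $(-\infty,b]$.
\item Suppose two evolving height functions on $(-\infty,b]$ follow the arrows at all $x<b$. If they are ordered at time $0$, and at $b$ during $[0,t]$, then they are ordered at time $t$.
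\end{itemize}

\subsection{Stationary solutions}
The \emph{current} of a measure $\mu$ is
\[J(\mu)=\int\bigl[p_0\eta(0)(1-\eta(1))-q_0\eta(1)(1-\eta(0))\bigr]\,d\mu .\]
If $\mu$ is invariant, this is the mean flux per unit time through every bond.

A \emph{stationary solution} is a process $\eta_t=\eta_0\circ\Theta_t$ such that $\eta_0$ is $\cF_0$-measurable and $S_{s,t}\eta_s=\eta_t$ almost surely for $s<t$. Stationary sink solutions are defined in the same way. By ergodicity of the shifts, the law of a stationary solution lies in $\Ie$. Likewise the joint law of two stationary solutions is an extremal invariant measure of the coupled process.

If a stationary solution has current $J$, then $h_t(x)/t\to J$ almost surely as $t\to\pm\infty$. We also use the Kesten--Spitzer--Whitman theorem \cite[Section 6.3]{Dur}: the partial sums of an ergodic, integrable, centered, integer-valued sequence vanish infinitely often. Thus, for two stationary solutions with the same current,
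\begin{equation}\label{rec}
h_n(x)-h_n'(x)=h_0(x)-h'_0(x)\quad\text{for infinitely many $n\in\mathbb N$, almost surely.}
\end{equation}

\section{Main results}\label{sec:main}

\subsection{Busemann process}
The first theorem realizes all extremal measures in the same noise.

\begin{theorem}\label{thm:1f1s}
Each $\mu\in\Ie$ is the law of an almost surely unique stationary solution $\eta^\mu$. If $\zeta$ has law $\mu$ and is independent of the arrows, then $S_{-t,0}\zeta\to\eta^\mu_0$ in probability as $t\to\infty$.
\end{theorem}

The height increments of the solutions $\eta^\mu$ form the Busemann process of the model. Write $\mu\le\mu'$ if $\eta_0^\mu\le\eta_0^{\mu'}$ almost surely. This implies stochastic domination.

\subsection{Ergodicity}
Let $X_n$ be the countable set of configurations obtained from $\one_{\{x>n\}}$ by moving finitely many particles. By Lemma \ref{lm:zero} it carries a unique invariant measure $\beta_n$, a \emph{blocking measure}. Set
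\[\cC=\{\mu\in\Ie:J(\mu)>0\}\cup\{\delta_{\mathbf0},\delta_{\mathbf1}\}.\]

\begin{theorem}\label{thm:chain}
Assume only \eqref{rates}.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\Ie=\cC\cup\{\beta_n:n\in\Z\}$.
\item $\cC$ is compact and totally ordered.
\item The maximal current $J^*=\max_\cC J$ is positive. It equals $\lim_{t\to\infty}t^{-1}\E g_t(0)$, where $g_t(0)$ is the flux through bond $0$ from the initial condition $\one_{\{x\le0\}}$.
\item There are $\mu_*^-\le\mu_*^+$ in $\cC$ such that, on $\cC$, the current is strictly increasing on $\{\mu\le\mu_*^-\}$, equal to $J^*$ on $\{\mu_*^-\le\mu\le\mu_*^+\}$, and strictly decreasing on $\{\mu\ge\mu_*^+\}$.
\end{enumerate}
In particular, each current in $(0,J^*)$ is carried by at most two extremal invariant measures.
\end{theorem}

We speak of a \emph{local defect} if, for some $R\ge1$,
\begin{equation}\label{local}
(p_x,q_x)=(p,q)\qquad\text{for }|x|\ge R.
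\end{equation}
In this case put $f(\rho)=(p-q)\rho(1-\rho)$.

\begin{theorem}\label{thm:local}
Assume \eqref{local}. Then $J^*=f(\rho_*)$ for some $\rho_*\in(0,1/2]$, and the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item The elements of $\cC$ with current less than $J^*$ form an increasing, weakly continuous family $\mu_\rho$, $\rho\in[0,\rho_*)\cup(1-\rho_*,1]$, with $J(\mu_\rho)=f(\rho)$. Moreover $\mu_\rho\to\mu_*^-$ as $\rho\nearrow\rho_*$, and $\mu_\rho\to\mu_*^+$ as $\rho\searrow1-\rho_*$.
\item For $\rho<\rho_*$, the measures $\mu_\rho$ and $\nu_\rho$ can be coupled to agree at all but finitely many negative sites. For $\rho>1-\rho_*$ the same holds at the positive sites.
\item If $J^*<f(1/2)$, then $\mu_*^-=\mu_*^+$. We denote this measure by $\mu_*$.
\end{enumerate}
\end{theorem}

Since $J^*\le\inf_xp_x$, part (c) applies as soon as some $p_x$ is below $(p-q)/4$. For the model \eqref{slow}, the theorem of \cite{BSiS} states that the limiting current from the step initial condition is less than $1/4$ for every $r<1$. This gives the full classification.

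\begin{corollary}\label{cor:slow}
For TASEP with a slow bond of any rate $r\in(0,1)$, we have $\rho_*<1/2$ and
\[\Ie=\{\mu_\rho:\rho\in[0,\rho_*)\cup(1-\rho_*,1]\}\;\cup\;\{\mu_*\}\;\cup\;\{\delta_{\one_{\{x>n\}}}:n\in\Z\}.\]
\end{corollary}

\subsection{Synchronization}
Write $\eta^\rho$ and $\eta^{*\pm}$ for the stationary solutions with laws $\mu_\rho$ and $\mu_*^\pm$.

\begin{theorem}\label{thm:sync}
Assume \eqref{local}. Let $\zeta\in X$ have left density $\lambda$ and right density $\lambda'$. The following hold as $t\to\infty$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\lambda<\rho_*$ and $\lambda+\lambda'<1$, then $S_{-t,0}\zeta\to\eta_0^{\lambda}$ in probability.
\item If $\lambda'>1-\rho_*$ and $\lambda+\lambda'>1$, then $S_{-t,0}\zeta\to\eta_0^{\lambda'}$ in probability.
\item If $\lambda\ge\rho_*$ and $\lambda'\le1-\rho_*$, then $\P\{\eta_0^{*-}(x)\le(S_{-t,0}\zeta)(x)\le\eta_0^{*+}(x)\}\to1$ for each $x$.
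\end{enumerate}
\end{theorem}

Hence the process started from $\zeta$ converges in law to $\mu_\lambda$ in case (a) and to $\mu_{\lambda'}$ in case (b). In case (c) it converges to $\mu_*$ whenever $J^*<f(1/2)$. The three cases cover all densities except the shock line $\lambda=1-\lambda'<\rho_*$.

\section{Open problems}\label{sec:OP}

\begin{problem}
Is $\mu_*^-=\mu_*^+$ for a local defect with $J^*=f(1/2)$? For general rates, can more than two extremal measures have current $J^*$?
\end{problem}

\begin{problem}
For general rates, or for i.i.d.\ rates, does every current in $(0,J^*)$ occur twice?
\end{problem}

\begin{problem}
Describe the limit points of the process started on the shock line.
\end{problem}

\section{Construction of the Busemann process}\label{sec:constr}

A pair $(\eta,\eta')$ has a \emph{discrepancy} at $x$ if $\eta(x)\ne\eta'(x)$. Its sign is that of $\eta(x)-\eta'(x)$. The signs, read from left to right, form the \emph{word} of the pair, and a \emph{block} is a maximal run of equal signs. An arrow on a bond whose sites carry opposite signs annihilates both discrepancies. Every other arrow leaves the word unchanged. The pair \emph{crosses} if its word consists of two infinite blocks.

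\begin{lemma}\label{lm:null}
Let $\bar\mu$ be invariant for two coupled copies of \eqref{gen}, or of the sink dynamics. If $\bar\mu(B)=0$, then $\bar\mu(\mathsf r_x^{-1}B)=0$.
\end{lemma}

\begin{proof}
Start the pair from $\bar\mu$. By the Mecke formula, the state at time $1$ almost surely avoids $B$ also after a right arrow is inserted on $x$ at an independent uniform time in $[0,1]$. Given the other arrows, there is a positive chance that it comes after all those on $x-1,x,x+1$. Its effect is then to apply $\mathsf r_x$ to the final state.
\end{proof}

\begin{lemma}\label{lm:word}
Under an invariant measure $\bar\mu$ of the coupled process, the pair is almost surely ordered or crosses.
\end{lemma}

\begin{proof}
Let $a_x$ be the probability that $x$ and $x+1$ carry opposite signs. Discrepancies enter $[-n,n]$ at rate at most $4\overline p$, so stationarity gives $\sum_xa_x<\infty$.

Let $a_{x,k}$ be the probability that $[x,x+k]$ contains both signs. With a probability $c_k>0$ that does not depend on $x$, the only arrows that touch this interval during $[0,1]$ are internal right arrows that sort it. Two sorted configurations are ordered, so if both signs were present, an annihilation occurred. Thus $c_ka_{x,k}\le2\overline p\sum_{y=x}^{x+k}a_y$, which tends to $0$ as $|x|\to\infty$.

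Let $\alpha_x$ be the probability that $x$ carries a discrepancy and the nearest one to its left has the opposite sign. Define $\alpha'_x$ with right in place of left. Then $\sum_{x=1}^N\alpha_x\le\sum_{x=1}^Na_{x-k,k}+N/k+1$ for every $k$, and similarly for $\alpha'_{-x}$. Hence $\liminf_n(\alpha_{n+1}+\alpha'_{-n-1})=0$.

Let $V_n$ be the number of sign changes of the word on $[-n,n]$. It can increase only when a discrepancy enters, and the mean rate of increase is at most $2\overline p(\alpha_{n+1}+\alpha'_{-n-1})$. Let $B_x$ be the event that $x$ and $x+1$ carry opposite signs and one of these two discrepancies is a whole block. On $B_x$, an arrow on $x$ strictly decreases $V_n$ for every $n>|x|$. Stationarity of $V_n$ therefore gives $\bar\mu(B_x)=0$.

Suppose the word has a sign change and a finite block. Take a finite block and an adjacent block, and let $m$ be the smaller of their lengths. Sort, by right arrows, the interval spanned by the $m$ discrepancies on each side of their interface. All $2m$ are annihilated, and just before the last annihilation the pair lies in some $B_x$. By Lemma \ref{lm:null}, such pairs form a null set.
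\end{proof}

\begin{lemma}\label{lm:cross}
Let $\bar\mu$ be an extremal invariant measure of the coupled process, and let $J,J'$ be the currents of its marginals. Then one of the following holds almost surely:
\begin{itemize}
\item $\eta\le\eta'$, or $\eta\ge\eta'$;
\item the pair crosses with the plus block on the left, and $J>J'$;
\item the pair crosses with the minus block on the left, and $J<J'$.
\end{itemize}
\end{lemma}

\begin{proof}
Each order and each type of crossing is preserved by the dynamics, so has probability $0$ or $1$. Suppose the plus block is on the left. Then $D_t=h_t-h'_t$ first decreases and then increases in $x$. Its minimum $m_t$ rises by one at each annihilation and is otherwise constant. The process $D_t(0)-m_t$ is finite and stationary. By the ergodic theorem, $J-J'$ equals the total annihilation rate $\sum_x(p_x+q_x)a_x$. This rate is positive by Lemma \ref{lm:null}, because finitely many right arrows bring two opposite signs together.
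\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1f1s}]
The random measures $\mu\circ S_{-t,0}^{-1}$ form a martingale in $t$. They converge almost surely to an $\cF_0$-measurable limit $\mu^\omega$ with mean $\mu$, and $\mu^\omega\circ S_{0,t}^{-1}=\mu^{\Theta_t\omega}$. So $\bar\mu=\E[\mu^\omega\otimes\mu^\omega]$ is invariant for the coupled process.

Since $\mu$ is extremal, almost every extremal component of $\bar\mu$ has both marginals equal to $\mu$. By Lemma \ref{lm:cross} such a component is ordered, hence concentrated on the diagonal. Therefore $\mu^\omega$ is a point mass, and its location $\eta^\mu_0$ defines a stationary solution. The convergence claim follows. Uniqueness follows by applying Lemma \ref{lm:cross} to two stationary solutions with law $\mu$.
\end{proof}

\section{Approximate superposition}\label{sec:super}

Let $v$ be the height function of a solution of \eqref{gen} on $t\ge0$. Let $u$ be either the height function of another solution, on $I=\Z$, or that of a solution with a sink at $b$, on $I=(-\infty,b]$. Assume that the initial data are $\cF_0$-measurable and that the configuration of $u$ is below that of $v$. Then $w=u-v$ is nondecreasing in $x$, with steps $0$ or $1$. The \emph{interior} of $I$ is $\Z$ in the first case and $(-\infty,b)$ in the second.

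\begin{lemma}\label{lm:super}
There are nonnegative random variables $A^c_t$, $c\in\Z$, $t\ge0$, and a constant $C=C(\kappa)$ such that
\begin{equation}\label{Atail}
\P(A_t^c\ge m\mid u,v)\le C\kappa^{m/2},\qquad m\ge0,
\end{equation}
and the following holds almost surely, simultaneously for all $c$, $t$ and $g$. Let $g$ be an evolving height function on $I$ that follows the arrows in the interior. Suppose $g\ge\min(u,v+c)$ at time $0$ and, in the half-line case, at $b$ during $[0,t]$. Then
\begin{equation}\label{super}
g_t(x)\ge\min\{u_t(x),v_t(x)+c\}-\bigl(A_t^c-|w_t(x)-c|\bigr)^+,\qquad x\in I.
\end{equation}
\end{lemma}

A union bound in \eqref{Atail} shows that the largest error
\begin{equation}\label{K}
K_t(x)=\sup_c\bigl(A_t^c-|w_t(x)-c|\bigr)^+\qquad\text{satisfies}\qquad\P(K_t(x)\ge m)\le C'(\kappa)\,\kappa^{m/2}.
\end{equation}
So \eqref{super} can be used with a random $c$.

\begin{proof}[Proof of Lemma \ref{lm:super}]
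Let $\Phi_c$ be the set of $\phi:\Z\to\Z$ with increments in $\{0,1\}$ that equal $(\ell-c)^+$ for large $|\ell|$. The excess $\phi(\ell)-(\ell-c)^+$ is nonnegative, nondecreasing for $\ell\le c$, and nonincreasing for $\ell\ge c$. Write $|\phi|$ for its sum over $\ell$. Then
\begin{equation}\label{excess}
0\le\phi(\ell)-(\ell-c)^+\le\bigl(|\phi|-|\ell-c|\bigr)^+.
\end{equation}
The elements of $\Phi_c$ correspond to integer partitions, and $|\phi|$ is the size. So there is a probability measure $\pi$ on $\Phi_c$ proportional to $\kappa^{|\phi|}$, and $\pi(|\phi|\ge m)\le C\kappa^{m/2}$.

Call an interior bond $x$ \emph{active} if $w(x+1)-w(x-1)=2$. Its two sites are then empty for $u$ and occupied for $v$, so an arrow on it changes neither. Start from $\phi_0(\ell)=(\ell-c)^+$. At a right or left arrow on an active bond $x$ with $w(x)=\ell$, replace $\phi(\ell)$ by
\[\max\{\phi(\ell-1),\phi(\ell+1)-1\}\qquad\text{or}\qquad\min\{\phi(\ell-1)+1,\phi(\ell+1)\},\]
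respectively. The first move can only lower $\phi$, and the second can only raise it. Put $A_t^c=|\phi_t|$.

By Lemma \ref{lm:idle}, given $(u,v)$ the arrows on active bonds are Poisson with their original rates. Build a second process that starts from $\pi$, uses these arrows, and has extra raising moves at rate $\kappa p_x-q_x$ on each active bond $x$. It stays above $\phi_t$. At every $\ell$ and every time, its raising rate is $\kappa$ times its lowering rate, so its law is always $\pi$. There is no explosion, because the total jump rate is at most a constant times $1+|\phi|$. This proves \eqref{Atail}.

Define the height function $k_t=u_t-\phi_t(w_t)$. We check that it follows the arrows at an interior bond $x$. If $x$ is active, then $u$ is constant on $\{x-1,x,x+1\}$ and the moves of $\phi$ are exactly \eqref{update} for $k$. No other bond has the same value of $w$, so $k$ is unchanged elsewhere. If $x$ is not active, then $\phi$ is affine with slope $0$ or $1$ on $[w(x-1),w(x+1)]$. On the three bonds, $k$ then differs by a constant from $u$ or from $v$, both before and after the arrow.

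By \eqref{excess}, $k\le\min(u,v+c)$ at all times. Comparison gives $g_t\ge k_t$, and \eqref{excess} then gives \eqref{super}.
\end{proof}

Given a solution $h$ and a bond $y$, let $\emp$ be the solution obtained by emptying the sites $x>y$ at time $0$. Let $\ful$ be the one obtained by filling the sites $x\le y$. Both are normalized to equal $h_0$ at $y$, so $h_0=\min(\emp_0,\ful_0)$.

\begin{corollary}\label{cor:cut}
There are random variables $A_t$, tight uniformly in $t$, $y$ and the initial data, with the following property. If one of $\emp_t(x)$, $\ful_t(x)$ exceeds $h_t(x)+A_t$, then the other equals $h_t(x)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lm:super} with $u=\emp$, $v=\ful$, $g=h$, $c=0$ and $A_t=A_t^0$. We have $h\le\min(u,v)$. If $h_t(x)<\min(u,v)_t(x)$, then \eqref{super} gives $h_t(x)\ge\max(u,v)_t(x)-A_t$. So under the hypothesis $h_t(x)=\min(u,v)_t(x)$.
\end{proof}

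\begin{lemma}\label{lm:zero}
Each $X_n$ carries a unique invariant measure $\beta_n$. Every $\mu\in\Ie$ has $J(\mu)\ge0$. Those with $J(\mu)=0$ are exactly $\delta_{\mathbf0}$, $\delta_{\mathbf1}$ and the $\beta_n$.
\end{lemma}

\begin{proof}
Take $u\equiv0$, $v(x)=-x$ and $c=n$ in the proof of Lemma \ref{lm:super}. Then $k=-\phi$ is the solution started from $\one_{\{x>n\}}$. By \eqref{Atail} its laws are tight on $X_n$, so an invariant measure $\beta_n$ exists. It is unique because $\one_{\{x>n\}}$ can be reached from every state of $X_n$. Its current is zero. Also by \eqref{Atail}, $\beta_n\to\delta_{\mathbf0}$ as $n\to\infty$ and $\beta_n\to\delta_{\mathbf1}$ as $n\to-\infty$.

A height function with $h_0(0)=0$ lies above $-x^+$. Hence $h_t(0)\ge-A^0_t$, and $J(\mu)\ge0$.

If $J(\mu)=0$, then Lemma \ref{lm:cross} shows that $\mu$ is comparable with every $\beta_n$. If it is below all of them, it is $\delta_{\mathbf0}$. If it is above all of them, it is $\delta_{\mathbf1}$. Otherwise it lies between two of them, so it is supported on $\bigcup_nX_n$ and equals some $\beta_n$.
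\end{proof}

The next lemma shows that a sink has only a tight effect on a solution that is overtaken from the left by a stronger stream.

\begin{lemma}\label{lm:sink}
Let $\eta,\eta'$ be stationary solutions with currents $J>J'$. Suppose that $\eta'\le\eta$, or that they cross with the plus block on the left. Fix $b$. Let $N(s,t)$ be the flux of $\eta'$ through $b$ during $(s,t]$. Let $\NL(s,t)$ be the flux of the solution with a sink at $b$ that starts from $\eta'_s$ at time $s$. Then the nonnegative variables $\NL(s,t)-N(s,t)$, $s<t$, are tight.
\end{lemma}

\begin{proof}
We may take $s=0$. Put $D=h-h'$. There are infinitely many plus signs to the left of $b$. In the ordered case this holds because their flux through $b$ tends to infinity. There are finitely many minus signs to the left of $b$. Let $n_0$ be their number at time $0$. In particular $D_0(x)\to\infty$ as $x\to-\infty$.

Let $u$ be the sink solution from $\min(\eta_0,\eta'_0)$, with $u_0=h'_0$ far to the left. Then $h'_0\le u_0\le h_0'+n_0$, and so
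\[0\le\NL(0,t)-N(0,t)\le u_t(b)-h'_t(b).\]
Set $M_t=\max_{0\le s\le t}D_s(b)-D_t(b)$. By stationarity, $M_t$ is stochastically dominated by $\sup_{s\le0}D_s(b)-D_0(b)$, which is finite since $J>J'$.

Apply Lemma \ref{lm:super} with $v=h$, $g=h'+n_0$ and $c=-\max_{0\le s\le t}D_s(b)$. We have $g\ge u$ at time $0$, and $g\ge v+c$ at $b$ during $[0,t]$. Hence, for $x<b$,
\[h'_t(x)+n_0+K_t(x)\ge\min\bigl\{u_t(x),\ h'_t(x)+D_t(x)-D_t(b)-M_t\bigr\}.\]
The law of $D_t(x)-D_t(b)$ does not depend on $t$. So we can fix $x$ such that
\[D_t(x)-D_t(b)-M_t>n_0+K_t(x)\]
has probability as close to one as we wish, uniformly in $t$. On this event $u_t(x)-h'_t(x)\le n_0+K_t(x)$. Therefore $u_t(b)-h'_t(b)\le n_0+K_t(x)+b-x$.
\end{proof}

\section{Absence of stationary shocks}\label{sec:shock}

\begin{proposition}\label{pr:shock}
If two stationary solutions cross, then the smaller of their currents is zero.
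\end{proposition}

\begin{proof}
Label the solutions so that the plus block of $(\eta,\eta')$ is on the left. Then $J>J'\ge0$. Let $N(s,t)$ be the flux of $\eta'$ through bond $0$.

\emph{Step 1: the flux has bounded fluctuations.}
The reflected pair also crosses with the plus block on the left. Apply Lemma \ref{lm:sink} with $b=-1$ to the pair and to its reflection. We obtain variables $\NL(s,t)$ and $\NR(s,t)$. The first is a function of $\eta'_s$ and the later arrows on bonds $x<0$. The second is a function of $\eta'_s$ and the later arrows on bonds $x>0$. For each $\varepsilon>0$ there is an $M$ such that, for all $s<t$, each of them is within $M$ of $N(s,t)$ with probability at least $1-\varepsilon$.

Fix $t>0$ and let $T>0$. Then $N=N(0,t)$ is within $2M$ of $\NL(-T,t)-\NL(-T,0)$ with probability at least $1-2\varepsilon$, and the same holds with $\NR$. Keep the arrows before time $-T$. Resample the later arrows on bonds $x\ge0$, which leaves $\NL(-T,\cdot)$ unchanged. Then resample the later arrows on bonds $x<0$, which leaves the new $\NR(-T,\cdot)$ unchanged. If $\tilde N$ is the resulting flux, then
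\begin{equation}\label{sym}
\P(|N-\tilde N|>8M)\le8\varepsilon.
\end{equation}

Given $\cF_{-T}$, the variables $N$ and $\tilde N$ are independent and have the same law. As $T\to\infty$, this conditional law converges in total variation to the law of $N$, by backward martingale convergence and tail triviality. So \eqref{sym} holds for two independent copies of $N(0,t)$, with $M$ independent of $t$.

Let $m_t$ be a median of $N(0,t)$. By symmetrization, the variables $N(0,t)-m_t$ are tight. Since $N(0,2t)=N(0,t)+N(t,2t)$, the differences $m_{2t}-2m_t$ are bounded. Since $m_t/t\to J'$, it follows that $m_t-J't$ is bounded. Thus
\begin{equation}\label{tight}
\{N(0,t)-J't:t>0\}\quad\text{is tight.}
\end{equation}

\emph{Step 2: a periodic factor.}
Suppose $J'>0$. Put $\tau=1/(2J')$ and $Y=N(0,\tau)-\frac12$. For $n\in\mathbb N$, define a unitary operator on $L^2(\Omega)$ by $UF=e^{2\pi iY/n}\,F\circ\Theta_\tau$. Then
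\[\E[U^k1]=\E\exp\bigl\{2\pi i\,(N(0,k\tau)-J'k\tau)/n\bigr\}.\]
By \eqref{tight} we can choose $n$ so that the real part is at least $1/2$ for all $k\ge1$. The mean ergodic theorem gives $F\ne0$ with $UF=F$.

Because $N(0,\tau)$ is an integer, $e^{2\pi iY}=-1$. Hence $F^n\circ\Theta_\tau=-F^n$. Ergodicity of $\Theta_{2\tau}$ makes $F^n$ constant, and the constant must be zero. This is a contradiction.
\end{proof}

\section{Ergodic solutions}\label{sec:erg}

\begin{lemma}\label{lm:uni}
Let $\eta^1\le\eta^2\le\eta^3$ be stationary solutions with currents $J_1,J_2,J_3$. Then $J_2\ge\min(J_1,J_3)$. If $J_1=J_2<J_3$, then $\eta^1=\eta^2$.
\end{lemma}

\begin{proof}
Fix a site $z$ and normalize the heights by $h^i_0(z-1)=0$. Then $h_0^2\ge\min(h_0^1,h_0^3)$. Apply Lemma \ref{lm:super} with $u=h^1$, $v=h^3$, $g=h^2$ and $c=0$. By Borel--Cantelli, $A^0_n/n\to0$ almost surely, which gives the first claim.

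If $J_1<J_3$, then $w_n(z)/n\to J_1-J_3<0$, and the error in \eqref{super} vanishes for large $n$. So $h^2_n(z)\ge h^1_n(z)$ for all large $n$. If also $J_1=J_2$, then \eqref{rec} yields $h_0^2(z)\ge h^1_0(z)$. This says that $\eta_0^2(z)\le\eta_0^1(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Part (a) is Lemma \ref{lm:zero}. The total order in (b) follows from Lemma \ref{lm:cross} and Proposition \ref{pr:shock}.

For compactness, note that a sequence in $\cC$ has a monotone subsequence. The corresponding solutions converge almost surely to a stationary solution, whose law lies in $\Ie$. A solution comparable with a blocking solution has finitely many particles to the left of $0$ or finitely many holes to the right of $0$, so its current is not positive. Hence the limit is not blocking, and it belongs to $\cC$.

For (c), the step height function $g_0(x)=(-x)^+$ lies above every height function that vanishes at $0$. So $\E g_t(0)\ge J^*t$. Along any sequence of times on which the Ces\`aro averages of the laws of the step process converge, $t^{-1}\E g_t(0)$ converges to the current of the limit. The limit is invariant, so this current is at most $J^*$. Hence $t^{-1}\E g_t(0)\to J^*$, and $J^*>0$ by Lemma \ref{lm:pos}. The argument also shows that
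\begin{equation}\label{steplim}
\text{every Ces\`aro limit of the step process is a mixture of elements of $\cC$ with current $J^*$.}
\end{equation}

For (d), the maximizers of $J$ form a compact chain. Let $\mu_*^-$ and $\mu_*^+$ be its least and greatest elements. By Lemma \ref{lm:uni}, $J=J^*$ between them. The same lemma with $\eta^3=\eta^{*-}$ shows that $J$ is strictly increasing up to $\mu_*^-$. Reflection gives the claim beyond $\mu_*^+$.
\end{proof}

We next give a criterion for uniqueness at the maximal current. Call a stationary solution $\eta$ with current $J$ \emph{congested} if, for some $b$, the flux of the solution with a sink at $b$ started from $\eta_0$ satisfies
\[\liminf_{t\to\infty}\NL(0,t)/t>J\qquad\text{almost surely.}\]
By comparison, the same then holds for every smaller $b$.

\begin{proposition}\label{pr:cong}
Let $\eta$ be congested, with current $J>0$. If $\eta'\ge\eta$ is a stationary solution with current $J$, then $\eta'=\eta$.
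\end{proposition}

\begin{proof}
Suppose that $\P\{\eta_0'(z)>\eta_0(z)\}=\delta>0$ for some $z$. Take $b<z$ as in the definition of congestion. For $y<b$ and $s\ge0$, let $G_{s,y}$ be the event that filling the sites $x\le y$ of $\eta$ at time $s$ never changes the flux through $b$ after time $s$.

\emph{Step 1: $\P(G_{s,y})\to1$ as $y\to-\infty$.}
This probability does not depend on $s$, so take $s=0$. Let $v=\ful$ be the solution filled at $y$, and let $u$ be the sink solution from $h_0$. The difference $v-h$ is nonnegative and nonincreasing in $x$. With $A^0_n$ from Lemma \ref{lm:super} for the pair $(u,v)$, consider three conditions:
\begin{enumerate}[label={\rm(\arabic*)}]
\item $u_n(b)-h_n(b)\ge2\sqrt n$;
\item $A_n^0\le\sqrt n$;
\item some bond in $[b-\sqrt n,b]$ has no arrows during $[n,n+1]$.
\end{enumerate}
The probability that they hold for all $n\ge n_0$ tends to one as $n_0\to\infty$, uniformly in $y$. For (1) this is congestion, and for (2) it is \eqref{Atail}.

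Suppose they hold at $n$, and that $h=v$ at $b$ during $[0,n]$. Then \eqref{super} applies with $g=h$ and $c=0$. For $x\in[b-\sqrt n,b]$ we have $w_n(x)\ge w_n(b)-\sqrt n\ge A_n^0$. Therefore $h_n(x)=v_n(x)$ at all these bonds. At the bond in (3) the equality persists until time $n+1$. Since $v-h$ is monotone in $x$, it also persists at $b$.

For fixed $n_0$, the probability that $h=v$ at $b$ during $[0,n_0]$ tends to one as $y\to-\infty$. Induction on $n$ completes Step 1.

\emph{Step 2: a discrepancy escapes.}
Put $D=h'-h$, which is nonincreasing in $x$. At time $s$, the function $h'_s-D_s(y)$ lies below the version of $h_s$ filled at $y$. Hence on $G_{s,y}$,
\begin{equation}\label{trap}
D_t(b)\le D_s(y)\qquad\text{for all }t\ge s.
\end{equation}

Tag the hole of $\eta$ that starts at $z$, with the holes keeping their order. Its position $Z_s$ tends to $-\infty$ because $J>0$. Choose first $y$ and then $s$ so that
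\[H=\{\eta'_0(z)>\eta_0(z)\}\cap\{Z_s\le y\}\cap G_{s,y}\]
has probability at least $\delta/2$. Let $H'$ be the event that, during $[0,s]$, no arrow joins the tagged hole to another hole of $\eta$. Such arrows do not affect $\eta$. The event $H$ is determined by $\cF_0$, the path of $\eta$, and the arrows after time $s$. By Lemma \ref{lm:idle}, $\P(H'\mid H)\ge e^{-4\overline ps}>0$.

On $H\cap H'$, the discrepancy that starts at $z$ travels with the tagged hole, and $D_t(Z_t)$ is constant on $[0,s]$. So
\[D_s(y)\le D_s(Z_s)=D_0(z)\le D_0(b)-1.\]
By \eqref{trap}, $D_t(b)<D_0(b)$ for all $t\ge s$. This contradicts \eqref{rec}.
\end{proof}

\section{Local defects}\label{sec:local}

In this section and the next, assume \eqref{local} and put $b=-R$. We use two results of \cite{Lig76} for constant rates $p>q$. The translation invariant stationary measures are the mixtures of the $\nu_\rho$, and each $\nu_\rho$ is extremal among all stationary measures.

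Let $\mu$ be invariant for \eqref{gen}. A Ces\`aro limit of its translates toward $+\infty$ is translation invariant and stationary for the constant rates, and it has current $J(\mu)$. Hence $J^*\le f(1/2)$. So there is a unique $\rho_*\in(0,1/2]$ with $f(\rho_*)=J^*$.

Enlarge $\Omega$ by independent arrows with rates $(p,q)$ on the bonds $|x|<R$. Together with the original arrows on $|x|\ge R$, they drive a homogeneous process. All earlier results hold on the enlarged space, and by uniqueness the solutions $\eta^\mu$ do not change. Theorems \ref{thm:1f1s} and \ref{thm:chain} give ordered stationary solutions $\xi^\rho$ of the homogeneous process, with laws $\nu_\rho$. The two processes have the same dynamics with a sink at $b$.

\begin{lemma}\label{lm:sigma}
Let $\eta'$ be a stationary solution of either process that lies below one with a larger current. As $T\to\infty$, the sink solutions started from $\eta'_{-T}$ at time $-T$ decrease to a stationary sink solution $\sigma[\eta']$. It has the same current as $\eta'$ and agrees with $\eta'$ at all but finitely many sites $x\le b$.

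Moreover, two ordered stationary sink solutions with the same current are equal.
\end{lemma}

\begin{proof}
Monotonicity in $T$ follows from comparison. The number of sites $x\le b$ at which the sink solution differs from $\eta'$ at time $0$ is $\NL(-T,0)-N(-T,0)$. It is nondecreasing in $T$ and tight by Lemma \ref{lm:sink}, so its limit is finite. The fluxes of $\eta'$ and $\sigma[\eta']$ through $b$ differ by an increment of this stationary quantity. Thus the currents agree.

The current of a stationary sink solution $\sigma$ is $p\,\P\{\sigma_0(b)=1\}$. So two ordered ones with the same current have no discrepancy at $b$. Finitely many right arrows bring the rightmost discrepancy to $b$. By Lemma \ref{lm:null} there are no discrepancies at all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\emph{Step 1: the least solution above a given inflow.}
Fix $\rho\in(0,1/2)$. Let $\sigma=\sigma[\xi^\rho]$, extended by zeros to the right of $b$. Its current is $f(\rho)$. Since $S_{s,t}\sigma_s\ge\sigma_t$, the configurations $S_{-T,0}\sigma_{-T}$ increase with $T$. Their limit defines a stationary solution $\eta\ge\sigma$. It has infinitely many particles on the left, so its law lies in $\cC$. Let $J$ be its current. We record three facts.
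\begin{enumerate}[label={\rm(\arabic*)}]
\item $J\le f(\rho)$. Indeed, the flux of $S_{0,t}\sigma_0$ through $b$ is at most that of $\sigma$, and the law of $S_{0,t}\sigma_0$ converges to that of $\eta_0$.
\item $\eta\le\eta^{*+}$. Indeed, $\sigma_0\le\one_{\{x\le0\}}$, so \eqref{steplim} gives $\E\eta_0(x)\le\E\eta_0^{*+}(x)$ for all $x$, and $\cC$ is a chain.
\item The sink solution from $\eta_0$ satisfies $\liminf_t\NL(0,t)/t\ge f(\rho)$ almost surely. This holds because $\eta_0\ge\sigma_0$.
\end{enumerate}
If $J<J^*$, then $\eta\le\eta^{*-}$ by (2). In that case Lemma \ref{lm:sink} and (3) give $J\ge f(\rho)$. Together with (1), this shows that
\begin{equation}\label{Jmin}
J=\min\{f(\rho),J^*\}.
\end{equation}

\emph{Step 2: parts {\rm(a)} and {\rm(b)}.}
For $0<\rho<\rho_*$, let $\mu_\rho$ be the law of $\eta$, and put $\mu_0=\delta_{\mathbf0}$. These measures lie below $\mu_*^-$ and realize every current in $[0,J^*)$. By Theorem \ref{thm:chain}(d), they increase with $\rho$ and are all the elements of $\cC$ strictly below $\mu_*^-$. Since $\cC$ is compact and $J$ is continuous and injective on $\{\mu\le\mu_*^-\}$, the family is continuous and converges to $\mu_*^-$.

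The stationary sink solutions $\sigma[\eta]\ge\sigma$ both have current $f(\rho)$. By Lemma \ref{lm:sigma} they are equal. So $\eta$ and $\xi^\rho$ agree at all but finitely many negative sites. Reflection gives the measures $\mu_\rho$ for $\rho>1-\rho_*$ and their properties.

\emph{Step 3: part {\rm(c)}.}
Suppose $\rho_*<1/2$, and take $\rho\in(\rho_*,1/2)$ in Step 1. By \eqref{Jmin}, $\eta$ has current $J^*<f(\rho)$. By (3) it is congested. Proposition \ref{pr:cong} gives $\eta=\eta^{*+}$.

Construct $\sigma$ for the reflected process, and let $\tilde\sigma$ be its reflection. Then $\tilde\sigma=1$ on the sites $x\le R$, so $\sigma\le\tilde\sigma$. Also $S_{s,t}\tilde\sigma_s\le\tilde\sigma_t$. Hence $S_{-T,0}\sigma_{-T}\le\tilde\sigma_0$ for all $T$, and $\eta\le\tilde\sigma$. So the reflection of $\eta$ lies above a stationary sink solution with current $f(\rho)$, and it is congested too. Proposition \ref{pr:cong} now gives $\eta=\eta^{*-}$.
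\end{proof}

\section{Synchronization}\label{sec:sync}

Normalize all height functions by $h_0(0)=0$, except the emptied and filled versions defined before Corollary \ref{cor:cut}. For $\rho<\rho_*$, Theorem \ref{thm:local} shows that $\eta_0^\rho$ has left density $\rho$ and $\eta_0^{1-\rho}$ has right density $1-\rho$. For fixed $x$, both $h^\rho_t(x)$ and $h_t^{1-\rho}(x)$ equal $f(\rho)t+o(t)$.

For $\lambda\in[0,\rho_*)$, let $\mathbb F_\lambda$ be the class of $\cF_0$-measurable configurations $\zeta$ such that, almost surely, $\zeta$ has left density $\lambda$ and
\[\limsup_{n\to\infty}\frac1n\sum_{x=1}^n\zeta(x)\le1-\rho_1\]
for some deterministic $\rho_1\in(\lambda,\rho_*)$. This class contains $\eta_0^\lambda$, because $\eta^\lambda\le\eta^{1-\rho_1}$.

The next lemma shows that a solution from $\mathbb F_\lambda$, observed near the origin at time $t$, depends only on the initial data near $-f'(\lambda)t$.

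\begin{lemma}\label{lm:loc}
Let $h$ be the solution from $\zeta\in\mathbb F_\lambda$. Fix $s>0$ and a bond $x$. Let $\emp$ and $\ful$ be the versions emptied and filled at $y=-\lceil st\rceil$. As $t\to\infty$:
\begin{enumerate}[label={\rm(\roman*)}]
\item if $s<f'(\lambda)$, then $\P\{\emp_t(x)=h_t(x)\}\to1$;
\item if $\lambda>0$ and $s>f'(\lambda)$, then $\P\{\ful_t(x)=h_t(x)\}\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho\in(\lambda,\rho_*)$. The function $h_0-h_0^\rho$ is bounded above on $(-\infty,b]$. Up to a constant that does not depend on $t$, the height $h_t(b)$ is therefore at most the sink height started from $h_0^\rho$. By Lemma \ref{lm:sink}, that height is $f(\rho)t+o(t)$. Letting $\rho\searrow\lambda$ gives
\begin{equation}\label{upper}
h_t(x)\le f(\lambda)t+o(t).
\end{equation}

For (i), choose $\rho\in(\lambda,\rho_1)$ with $f(\rho)-f(\lambda)>s(\rho-\lambda)$. On $[y,0]$ we have
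\[\ful_0-h_0^\rho\ge-(\rho-\lambda)st-o(t).\]
The bound extends to the left of $y$, because the configuration is full there. On $[0,\infty)$, the difference $h_0-h_0^{1-\rho}$ is bounded below. So $\ful_0$ lies above the minimum of $h_0^\rho-(\rho-\lambda)st-o(t)$ and $h_0^{1-\rho}-o(t)$. Apply Lemma \ref{lm:super} and \eqref{K} to the pair $(h^\rho,h^{1-\rho})$. We get
\[\ful_t(x)\ge\bigl(f(\rho)-s(\rho-\lambda)\bigr)t-o(t).\]
This exceeds \eqref{upper} by a positive multiple of $t$, and Corollary \ref{cor:cut} gives (i).

For (ii), choose $\rho\in(0,\lambda)$ with $f(\lambda)-f(\rho)<s(\lambda-\rho)$. On $(-\infty,y]$ we have
\[\emp_0-h_0^\rho\ge(\lambda-\rho)st-o(t).\]
The bound extends to the right of $y$, because the configuration is empty there. By comparison,
\[\emp_t(x)\ge\bigl(f(\rho)+s(\lambda-\rho)\bigr)t-o(t).\]
This again exceeds \eqref{upper} by a positive multiple of $t$, and Corollary \ref{cor:cut} gives (ii).
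\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sync}]
Let $\zeta^i\in\mathbb F_{\lambda_i}$ with $\lambda_1<\lambda_2$. Choose $s$ with $0<f'(\lambda_2)<s<f'(\lambda_1)$. The version of $\zeta^1$ emptied at $y=-\lceil st\rceil$ lies below the version of $\zeta^2$ filled at $y$, and the dynamics preserves this order. By Lemma \ref{lm:loc}, for each site $x$,
\begin{equation}\label{sand}
\P\{(S_{0,t}\zeta^1)(x)\le(S_{0,t}\zeta^2)(x)\}\to1.
\end{equation}

In case (a), $\zeta\in\mathbb F_\lambda$. Take $\lambda_1<\lambda<\lambda_2<\rho_*$, or $\lambda_1=0$ if $\lambda=0$. By \eqref{sand}, with probability tending to one, $(S_{0,t}\zeta)(x)$ lies between $\eta_t^{\lambda_1}(x)$ and $\eta_t^{\lambda_2}(x)$. Hence
\[\limsup_{t\to\infty}\P\{(S_{0,t}\zeta)(x)\ne\eta_t^\lambda(x)\}\le\E\bigl[\eta_0^{\lambda_2}(x)-\eta_0^{\lambda_1}(x)\bigr].\]
The right side tends to zero as $\lambda_1,\lambda_2\to\lambda$, by Theorem \ref{thm:local}(a). A time shift gives (a), and reflection gives (b).

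In case (c), let $\lambda_1<\lambda_2<\rho_*$. Remove from $\zeta$ all particles at positive sites and a regularly spaced fraction of the others, so that the result has left density $\lambda_2$. It belongs to $\mathbb F_{\lambda_2}$. By monotonicity and \eqref{sand},
\[\P\{(S_{0,t}\zeta)(x)\ge\eta_t^{\lambda_1}(x)\}\to1.\]
Letting $\lambda_1\nearrow\rho_*$ gives the lower bound in (c). Reflection gives the upper bound.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lm:idle}
Let $Y$ be a finite family of solutions or sink solutions with $\cF_0$-measurable initial data. Let $\Lambda\subset\Z\times(0,\infty)$ be a predictable set, determined by $Y$, such that an arrow at $(x,s)\in\Lambda$ would not change $Y_{s-}$. Given $\cF_0$, $Y$ and the arrows outside $\Lambda$, the arrows in $\Lambda$ are independent Poisson processes with their original rates.
\end{lemma}

\begin{proof}
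Replace the arrows in $\Lambda$ by those of an independent copy. Since $\Lambda$ is predictable, the new point processes have the original deterministic compensators and no common points. They therefore have the original law and are independent of $\cF_0$. The replacement changes neither $Y$ nor $\Lambda$, and the claim follows.
\end{proof}

\begin{lemma}\label{lm:pos}
The solution from $g_0(x)=(-x)^+$ satisfies $\E g_t(0)\ge\underline p(1-\sqrt\kappa)^2\,t/\log(1/\kappa)$.
\end{lemma}

\begin{proof}
Since $q_x\le\kappa p_x$, the generator applied to $\kappa^{g(x)}$ is at most
\[p_x(1-\kappa)\kappa^{g(x)}\bigl(\eta(x+1)-\eta(x)\bigr)=p_x\bigl[\kappa^{g(x-1)}+\kappa\cdot\kappa^{g(x+1)}-(1+\kappa)\kappa^{g(x)}\bigr].\]
So $W_t(x)=\kappa^{x/2}\,\E\kappa^{g_t(x)}$ satisfies
\[\partial_tW_t(x)\le p_x\bigl[\sqrt\kappa\,W_t(x-1)+\sqrt\kappa\,W_t(x+1)-(1+\kappa)W_t(x)\bigr].\]
We have $W_0\le1$. Also $W$ is bounded on bounded time intervals, because $g_0(x)-g_t(x)$ is at most the number of left arrows on $x$. The maximum principle gives $W_t\le e^{-\underline p(1-\sqrt\kappa)^2t}$. Jensen's inequality at $x=0$ completes the proof.
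\end{proof}

\end{document}
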